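# Infinite groups of finite exponent that are limits of finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large composite $N$ we construct an infinite two-generated group of exponent $N$ that is locally embeddable into finite groups, and hence sofic. We also show that every group $\langle a,b\mid w_1^N,\dots,w_t^N\rangle$ is large, whatever the words $w_j$ and however many there are. In particular, the restricted Burnside theorem has no local version.

## 1. Introduction

Let $F$ be the free group of rank $m\ge2$, and let $B(m,n)=F/F^n$. This group is infinite for all large $n$. This is due to Novikov and Adian for odd $n$, and to Ivanov [Iv] and Lysenok for even $n$. On the other hand, by Zelmanov's solution of the restricted Burnside problem [Ze], a finitely generated residually finite group of finite exponent is finite.

A finitely generated group is **LEF** (locally embeddable into finite groups) if, for each $L$, some finite group on the same generators satisfies exactly the same relations of length at most $L$. Residually finite groups are LEF, and LEF groups are sofic. We settle the following problem.

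> Is there an infinite finitely generated group of finite exponent that is sofic, or even LEF?

### Previous results

Weiss [We] asked whether the free Burnside groups are sofic; see [Pe, Question 9.4], and [Br, §7] for the LEF version. To my knowledge, no infinite finitely generated group of finite exponent was known to be sofic. Residually finite examples do not exist, and the existence of amenable ones is an old problem [Sa, §1].

Examples would exist if all hyperbolic groups were sofic. However, Sandhu and Thom [ST] have constructed a non-sofic hyperbolic group, and Ersoy [Er] has deduced that there are non-sofic groups of finite exponent.

A group is **large** if a subgroup of finite index maps onto a non-abelian free group. Lackenby [La] and Olshanskii–Osin [OO] proved that $F/\langle\!\langle w_1^N,\dots,w_t^N\rangle\!\rangle$ is large for suitable $N$ *depending on the words*. For a fixed exponent, Osajda [Os] used homology covers to prove that $B(m,qn)$, $q\geq 2$, acts with unbounded orbits on a CAT(0) cube complex whenever $B(m,n)$ is infinite. That action does not provide finite approximations.

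### New results

Call $n$ *admissible* if it is odd or divisible by $128$.

**Theorem A.** *For each $m\ge2$ there is $n_0$ with the following property. Let $n\ge n_0$ be admissible, let $q\ge2$, and put $R=F^n$ and $M=[R,R]R^q$. For every finite set $U\subset M$ there are a virtually special hyperbolic group $P$ and a homomorphism $\theta\colon F\to P$ with*
$$U\subset\ker\theta\subset M .$$
*Consequently $F/M$, an infinite group of exponent $qn$, is LEF.*

**Theorem B.** *Let $m\ge2$, and let $N$ be any sufficiently large composite integer.*

1. *There is an infinite $m$-generated LEF group of exponent $N$.*
2. *For all $t$ and all $w_1,\dots,w_t\in F$, the group $F/\langle\!\langle w_1^N,\dots,w_t^N\rangle\!\rangle$ is large.*
3. *For every $L$ there are arbitrarily large finite $m$-generated groups in which every word of length at most $L$ has order dividing $N$.*
4. *There is $d=d(N)$ such that (3) holds with finite simple groups on $d$ generators.*

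Part (2) applies, for example, to all the groups $\mathbb B(i)$ of Ivanov's construction with exponent $N$. We do not decide whether $B(m,n)$ itself is sofic, and the method does not cover prime exponents.

### Method

The key idea of [Iv], which extends Olshanskii's construction for odd exponents, is to build $B(m,n)$ as the limit of a tower of groups. At each step one kills the $n$-th power of a shortest element of infinite order, while keeping the finite subgroups under control. We use this tower in the geometric form due to Delzant–Gromov [DG] and Coulon [C1, C2].

There are two new steps.

* We run the induction *backwards*, from a given floor of the tower down to the free group. This shows that each floor has Cayley graphs with arbitrarily large generating sets and no induced 4-cycles (§§4–5).
* Such a Cayley graph cuts a locally finite piece out of a cube complex associated with a homology cover. The universal cover of this piece is hyperbolic, so Agol's theorem applies (§2).

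The use of homology covers follows Wise and Osajda [Os]. The use of a no-square condition to obtain hyperbolicity goes back to Gromov and Moussong.

## 2. Square-free graphs and cube complexes

A simple graph is *square-free* if it has no induced 4-cycle. A *clique* is a set of pairwise adjacent vertices. We use Gromov's link condition and the following three theorems.

* A CAT(0) cube complex is hyperbolic if $\min(a,b)$ is bounded over all grids $[0,a]\times[0,b]$ isometrically embedded in its 1-skeleton [Ge, Theorem 3.1].
* A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special [Ag]. It therefore has a finite-index subgroup that embeds in a right-angled Artin group, and it is residually finite [HW].
* A non-abelian subgroup of a right-angled Artin group maps onto the free group of rank two [AM].

**Proposition 2.1.** *Let $Q=F/R$ be any quotient of $F$, let $q\ge2$, and put $M=[R,R]R^q$. Let $\Delta$ be a locally finite, left-invariant, square-free graph with vertex set $Q$. Suppose that the word-metric ball of radius $\ell\ge1$ about $1$ is a clique of $\Delta$.*

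*Then there are a virtually special hyperbolic group $P$ and a homomorphism $\theta\colon F\to P$ such that $\ker\theta\subset M$ and $\ker\theta$ contains all elements of $M$ of length at most $\ell$.*

**Proof.** Let $\mathcal C$ be the Cayley graph of $Q$ for the basis of $F$. Its edge set $E$ has one edge from $g$ to $gs$ for each $g\in Q$ and each basis element $s$. All chains have coefficients in $\mathbb Z/q$.

For $w\in F$, let $z(w)$ be the 1-chain traced by $w$ starting at $1$. The map $w\mapsto(z(w),wR)$ is a homomorphism $F\to C_1(\mathcal C)\rtimes Q$. Since $H_1(\mathcal C;\mathbb Z/q)=R/M$, its kernel is $M$. We identify $\widehat Q=F/M$ with its image. This image contains $(z,1)$ for every cycle $z$.

*Step 1: the complex.* Let $T$ be the star-shaped tree with centre $*$ and set of leaves $\mathbb Z/q$. A *state* is a function $f\colon E\to\mathbb Z/q\cup\{*\}$ that equals $0$ at all but finitely many edges. States are the vertices of the restricted product of copies of $T$ indexed by $E$, which is a cube complex. We label each edge of this product by the coordinate $e\in E$ that it changes.

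Let $f^0$ be the 1-chain obtained from $f$ by replacing each $*$ with $0$, and let $[1]$ be the 0-chain given by the identity vertex. Put
$$S(f)=\operatorname{supp}\big([1]+\partial f^0\big)\ \cup\bigcup_{f(e)=*}\operatorname{ends}(e)\ \subset Q.$$
This finite set is non-empty, because the coefficients of $[1]+\partial f^0$ sum to $1$. If $f'$ is obtained from $f$ by setting the value at $e$ to $*$, then
$$S(f')=S(f)\cup\operatorname{ends}(e).\tag{1}$$

Call $f$ *allowed* if $S(f)$ is a clique of $\Delta$. Let $D$ be the union of the cubes all of whose vertices are allowed. By (1), a cube lies in $D$ exactly when its vertex with the most stars is allowed. Since $\Delta$ is locally finite and $S(f)\neq\emptyset$, the complex $D$ is locally finite.

Call $e,e'\in E$ *compatible* if $\operatorname{ends}(e)\cup\operatorname{ends}(e')$ is a clique. We claim:

$(\dagger)$ *A set of edges of $D$ at a vertex $f$ spans a cube of $D$ if and only if their labels are distinct and pairwise compatible.*

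Indeed, edges with distinct labels $e_j$ span a cube of the product. By (1), this cube lies in $D$ exactly when $S(f)\cup\bigcup_j\operatorname{ends}(e_j)$ is a clique. Each set $S(f)\cup\operatorname{ends}(e_j)$ is already a clique, so $(\dagger)$ follows.

In particular, the links of $D$ are flag, and $D$ is non-positively curved.

*Step 2: the action.* The group $\widehat Q$ acts on states by $(z,g)\cdot f=z+gf$, with the convention $a+*=*$. For $(z,g)\in\widehat Q$ we have $\partial z=[g]-[1]$, and therefore $S((z,g)\cdot f)=gS(f)$. So $\widehat Q$ acts on $D$.

Vertex stabilizers are finite. If $(z,g)$ fixes $f$, then $g$ preserves the finite non-empty set $S(f)$, and $g$ determines $z$ outside the finite set $f^{-1}(*)$.

There are finitely many orbits of vertices. Indeed, $\Delta$ has finitely many orbits of cliques. For a given $S(f)$ there are finitely many possibilities for the pair $(f^{-1}(*),\partial f^0)$. Two states with the same pair differ by a cycle, so they lie in one orbit.

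Let $s$ be a basis element and let $e$ be the corresponding edge of $\mathcal C$ at $1$. The zero state $\mathbf 0$ is joined to $s\cdot\mathbf 0$ by the path $c_s$ that changes the value at $e$ from $0$ to $*$ to $1$. This path lies in $D$, since $\ell\geq1$. Thus $\widehat Q$ preserves the component $D_0$ of $\mathbf 0$.

Let $\widetilde D$ be the universal cover of $D_0$. It is a CAT(0) cube complex. Let $P$ be the group of pairs consisting of an element of $\widehat Q$ and a lift of its action to $\widetilde D$. There is an exact sequence
$$1\to\pi_1D_0\to P\to\widehat Q\to1,$$
and $P$ acts properly and cocompactly on $\widetilde D$.

*Step 3: hyperbolicity.* Pull the labels back to $\widetilde D$, and consider an isometrically embedded grid $[0,a]\times[0,b]$ with $a,b\ge1$. Its 4-cycles bound squares, and opposite sides of a square have the same label. So every horizontal label is compatible with every vertical label.

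Let $V_1$ and $V_2$ be the sets of ends of the horizontal and vertical labels respectively. Every vertex of $V_1$ is equal or adjacent in $\Delta$ to every vertex of $V_2$. If each $V_j$ contained two distinct non-adjacent vertices, these four vertices would form an induced 4-cycle. So one of the two sets, say $V_1$, is a clique.

The bottom side of the grid is then a geodesic with pairwise compatible labels. It has at most $m\omega$ different labels, where $\omega$ is the largest size of a clique of $\Delta$. By $(\dagger)$, two consecutive edges with different labels span a square, so their labels can be interchanged. We thus obtain a geodesic of length $a$ in which equal labels are consecutive.

A subpath with constant label projects to a path without backtracking in a copy of $T$, so it has length at most $2$. Hence $a\le2m\omega$. It follows that $\widetilde D$ and $P$ are hyperbolic, and that $P$ is virtually special.

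*Step 4: the homomorphism.* Fix a lift $\tilde{\mathbf 0}$ of $\mathbf 0$. For a basis element $s$, let $\theta(s)$ be the lift of $sM$ that sends $\tilde{\mathbf 0}$ to the end of the lift of $c_s$ starting at $\tilde{\mathbf 0}$. The resulting homomorphism $\theta$ lifts $F\to\widehat Q$, so $\ker\theta\subset M$.

For a word $w$, the point $\theta(w)\tilde{\mathbf 0}$ is the end of the lift of a path $c_w$ from $\mathbf 0$ to $w\cdot\mathbf 0$. The path $c_w$ is a concatenation of translates of the paths $c_s^{\pm1}$. It changes only the coordinates in the set $E_w$ of edges traversed by $w$ in $\mathcal C$.

Suppose $|w|\le\ell$. If a state $f$ is zero outside $E_w$, then $S(f)$ lies in the ball of radius $\ell$, so $f$ is allowed. Thus $c_w$ lies in a contractible subcomplex $T^{E_w}\subset D_0$. If moreover $w\in M$, then $c_w$ is a null-homotopic loop. So $\theta(w)$ is a deck transformation fixing $\tilde{\mathbf 0}$, and $\theta(w)=1$. ∎

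## 3. The Burnside tower

This section states the known results that we need. Hyperbolicity constants refer to the four-point inequality.

The *cone* of radius $\rho$ over a length space $Y$ is $Y\times[0,\rho]$ with $Y\times\{0\}$ collapsed to an *apex*. Its metric is given by
$$\cosh d\big((y,t),(y',t')\big)=\cosh t\cosh t'-\sinh t\sinh t'\,\cos\min\Big\{\pi,\frac{d_Y(y,y')}{\sinh\rho}\Big\}.$$
The *cone-off* of a space along a family of subspaces is obtained by attaching a cone to each subspace and taking the induced length metric.

**Theorem 3.1** (Coulon, after Delzant–Gromov). *Fix $m\ge2$. There are positive constants $\delta_1,\alpha,c,n_1$, $\rho>10^{20}\delta_1$ and $\lambda<1$ with the following property. For every admissible $n\ge n_1$ there is a sequence of surjections*
$$F=G_0\to G_1\to G_2\to\cdots$$
*whose direct limit is the infinite group $B(m,n)$, and which satisfies the following for all $k$.*

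**(T1)** *$G_k$ acts metrically properly by isometries on a $\delta_1$-hyperbolic length space $X_k$. The space $X_0$ is a rescaled Cayley tree of $F$.*

**(T2)** *The kernel $\mathcal N_k$ of $G_k\to G_{k+1}$ is generated by the subgroups $H_v$ in a $G_k$-invariant family of pairs $(H_v,Y_v)_{v\in\mathcal V_k}$. Each $Y_v\subset X_k$ is $H_v$-invariant and $\alpha$-quasiconvex. For $w\ne v$, the projection of $Y_w$ to $Y_v$ has diameter at most $\alpha$. Every non-trivial element of $H_v$ moves every point of $X_k$ by at least $cn$.*

**(T3)** *Let $(\dot X_k,\dot d)$ be the cone-off of radius $\rho$ of the rescaled space $\lambda X_k$ along the $Y_v$, and identify $v$ with the apex over $Y_v$. Then $\dot X_k$ is $\delta_1$-hyperbolic, and $X_{k+1}=\dot X_k/\mathcal N_k$ with the quotient metric.*

**(T4)** *The stabilizer of $v$ in $\mathcal N_k$ is $H_v$. For $g\in\mathcal N_k\setminus\{1\}$ and $z\in\dot X_k$,*
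$$\dot d(z,gz)\ge\min\{\dot d(z,\mathcal V_k),\ \rho/5\}.$$

For odd $n$ this is the construction in [C1, Proposition 7.1 and Theorem 7.7]; see also [CSt, Proposition 10.1]. For $128\mid n$ it is the construction in [C2, Proposition 5.1 and §5], applied to the free group. Properties (T3) and (T4) are the small cancellation theorem used at each step; see [CSe, Theorem A.3] for a compact statement.

The order of the quantifiers matters. In these constructions, the rescaling factor $\lambda$ and the lower bound $c$ on stable translation lengths of loxodromic elements are determined by an auxiliary integer $n_1$. The exponent can then be any admissible $n\ge n_1$. We fix $n_1$ once and for all. The bound $cn$ holds because $H_v=\langle h^n\rangle$ with $h$ loxodromic. The bound on projections is the small cancellation bound on overlaps of axes.

Write $X=X_k$, with metric $d$. We use the following elementary properties of the cone-off [C1, §§4–5].

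* A point $(y,t)$ of a cone is at distance $t$ from the apex, and at distance $\rho-t$ from both $y$ and $X$. Distinct apices are at least $2\rho$ apart.
* For $x,y\in X$ we have $\dot d(x,y)\le\lambda d(x,y)$. If $\dot d(x,y)<2\rho$, then $\lambda d(x,y)<\pi\sinh\rho$.
* If $z$ lies in a cone and $\dot d(z,z')<\dot d(z,X)$, then $z'$ lies in the same cone, and $\dot d(z,z')$ equals the cone distance.

In particular, the natural equivariant map $\varphi_k\colon X_k\to X_{k+1}$ is $\lambda$-Lipschitz.

## 4. One floor of the tower

Fix $k$ and drop it from the notation. Write $\bar G=G_{k+1}$ and $(\bar X,\bar d)=X_{k+1}$, and denote images by bars.

**Throughout, $O(1)$ denotes a bound depending only on $\delta_1,\alpha,\rho,\lambda$. It depends on neither $n$ nor $k$.**

### Conventions

Put $\delta=10\delta_1$. A *segment* $[x,y]$ is a path from $x$ to $y$ whose length exceeds the distance between its ends by at most $\delta/10$. Subpaths of segments are segments. In $X$, $\dot X$ and $\bar X$, triangles of segments are $\delta$-slim and quadrilaterals are $2\delta$-slim.

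Write $A^{+r}$ for the closed $r$-neighbourhood of $A$. The set $A$ is *$r$-quasiconvex* if all segments with ends in $A$ lie in $A^{+r}$. The union $\operatorname{hull}(A)$ of all segments with ends in $A$ is path-connected and $2\delta$-quasiconvex.

Let $Y\subset X$ be $O(1)$-quasiconvex. A *projection* $\pi\colon X\to Y$ is the identity on $Y$ and assigns to each point a point of $Y$ that is nearest up to an error $\delta$. The following facts are standard.

* **(P1)** Any two projections differ by $O(1)$, and $d(\pi x,\pi y)\le d(x,y)+O(1)$.
* **(P2)** Either $d(\pi x,\pi y)=O(1)$, or every segment $[\pi x,\pi y]$ lies within $O(1)$ of every segment $[x,y]$.
* **(P3)** $\operatorname{diam}\pi([x,y])\le d(\pi x,\pi y)+O(1)$.

Choose projections $\pi_v$ onto the sets $Y_v$, and put $d_v(x,y)=d(\pi_vx,\pi_vy)$. This is a pseudometric on $X$.

Let $p\colon\dot X\to X$ be the radial projection. It is the identity on $X$, sends $(y,t)$ to $y$ for $t>0$, and sends each apex $v$ to some point of $Y_v$. Thus $\dot d(z,pz)\le\rho$. We record two consequences of §3.

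**(R)** *If $\dot d(z,z')\le\delta$, then either $d(pz,pz')=O(1)$, or $z$ and $z'$ both lie within $2\delta$ of one apex $v$. In the latter case $pz,pz'\in Y_v$.*

To see this, assume that $z$ is more than $\delta$ away from every apex. If $\dot d(z,X)\le\delta$, then $\dot d(pz,pz')\le4\delta<2\rho$. Otherwise $z$ and $z'$ lie in one cone, and their angle at the apex is less than $\pi$. In both cases $\lambda d(pz,pz')<\pi\sinh\rho$.

**(S)** *If $g\in\mathcal N\setminus\{1\}$ and $\dot d(z,gz)\le200\delta$, then $z$ lies within $200\delta$ of an apex $v$, and $g\in H_v$.*

The first assertion follows from (T4). It gives $\dot d(v,gv)\le600\delta<2\rho$, so $g$ fixes $v$.

### Three preliminary lemmas

The next three lemmas are versions of known facts: the Kapovich–Rafi lemma [KR], the bounded geodesic image property, and the Greendlinger lemma for rotating families [DGO]. We prove them in order to make the uniformity of the constants clear.

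**Lemma 4.1.** *Let $x,y\in X$. Let $\sigma$ be a segment from $x$ to $y$ in $X$, and let $\gamma$ be one in $\dot X$. Then $\sigma$ lies within $\dot d$-distance $O(1)$ of $\gamma$.*

**Proof.** Let $\pi\colon X\to\sigma$ be a projection, and put $r=\pi\circ p$. Then $r$ is the identity on $\sigma$.

We claim that if $\dot d(z,z')\le\delta$, then the part of $\sigma$ between $r(z)$ and $r(z')$ has $\dot d$-diameter at most some $C=O(1)$. In the first case of (R), this follows from (P1). In the second case, (P2) shows that this part either has length $O(1)$ or lies within $O(1)$ of $Y_v$. The set $Y_v$ has $\dot d$-diameter at most $2\rho$, so the claim follows.

Applying $r$ to a subdivided segment of $\dot X$, we can join any $a,b\in\sigma$ by a chain in $\sigma$ with at most $\dot d(a,b)/\delta+2$ steps, each of $\dot d$-length at most $C$. Among the chains in $\sigma$ from $x$ to $y$ with steps at most $C$, take one with the fewest steps. It is a quasigeodesic of $\dot X$ with constants $O(1)$. By the Morse lemma it lies within $O(1)$ of $\gamma$.

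Every point of $\sigma$ lies between two consecutive points $a,b$ of this chain. Since $\dot d(a,b)\le C$, applying the claim $O(1)$ times shows that the part of $\sigma$ between $a$ and $b$ has $\dot d$-diameter $O(1)$. ∎

**Lemma 4.2.** *If a segment $\gamma$ of $\dot X$ joins $x,y\in X$ and stays more than $2\delta$ away from the apex $v$, then $d_v(x,y)=O(1)$.*

**Proof.** If $z,z'\in\gamma$ and $\dot d(z,z')\le\delta$, then $d_v(pz,pz')=O(1)$. This follows from (R), (P1) and the bound in (T2) on the projections of the other sets $Y_w$. So the same conclusion holds for the ends of any subpath of $\gamma$ of length $O(1)$.

Now suppose that a subpath $[z,z']$ of $\gamma$ stays at distance at least $C$ from $v$. A segment of $\dot X$ from $pz$ to $pz'$ lies within $\rho+3\delta$ of this subpath. By Lemma 4.1, a segment of $X$ from $pz$ to $pz'$ stays at distance at least $C-O(1)$ from $Y_v$. Fix $C=O(1)$ large enough. Then (P2) gives $d_v(pz,pz')=O(1)$.

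Finally, cut $\gamma$ at its first and last points within distance $C$ of $v$, if there are any. The middle piece has length at most $2C+\delta$. Each other piece is a point or stays at distance at least $C$ from $v$. ∎

**Lemma 4.3.** *For $x\in X$ and $\nu\in\mathcal N\setminus\{1\}$, there are an apex $v$ and $h\in H_v$ such that*
$$\dot d(x,h\nu x)\le\dot d(x,\nu x)-5\delta\qquad\text{and}\qquad d_v(x,\nu x)\ge cn-O(1).$$

**Proof.** Let $\gamma$ be a segment of $\dot X$ from $x$ to $\nu x$. By (T4) its length is at least $\rho/5$. Divide it by points $z_0=x,z_1,\dots,z_l=\nu x$ into pieces of equal length $s\in[25\delta,50\delta]$.

Put $a_j=\bar d(\bar z_0,\bar z_j)$, so that $a_0=a_l=0$. Choose $0<j<l$ with $a_j$ maximal. The four-point inequality in $\bar X$ gives
$$a_j+\bar d(\bar z_{j-1},\bar z_{j+1})\le\max(a_{j-1},a_{j+1})+s+\delta.$$
Hence $\bar d(\bar z_{j-1},\bar z_{j+1})\le s+\delta<2s-6\delta$. So there is $h\in\mathcal N$ with $\dot d(z_{j-1},hz_{j+1})<2s-6\delta$.

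Since $\gamma$ is a segment, $h\ne1$. The element $h$ moves $z_{j+1}$ by at most $4s\le200\delta$, so $h\in H_v$ for some $v$, by (S). The triangle inequality through $z_{j-1}$ and $hz_{j+1}$ gives the first assertion.

As $h$ fixes $v$, we have $\dot d(x,v)+\dot d(v,h\nu x)\ge\dot d(x,\nu x)$. A path from $x$ to $h\nu x$ passing within $2\delta$ of $v$ therefore has length at least $\dot d(x,\nu x)-4\delta$, and so is not a segment. Lemma 4.2 now gives $d_v(x,h\nu x)=O(1)$.

By (P1) and (T2), $d_v(\nu x,h\nu x)\ge cn-O(1)$. The second assertion follows from the triangle inequality. ∎

### Descending one floor

**Lemma 4.4.** *There are constants $\beta,\tau=O(1)$ with the following property. Let $\Omega\subset X$ be non-empty and path-connected. Let $\bar Z\subset\bar X$ be a path-connected, $2\delta$-quasiconvex set that contains $\varphi(\Omega)$ and is invariant under a subgroup $\bar J\le\bar G$.*

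*Then there are a subgroup $J\le G$ mapping onto $\bar J$, and a $J$-invariant, path-connected, $2\delta$-quasiconvex set $Z\subset X$ containing $\Omega$, such that:*

* **(a)** *$\varphi(Z)\subset\bar Z^{+\beta}$;*
* **(b)** *if $\operatorname{diam}\pi_v(Z)>\tau$, then $H_v\le J$.*

**Proof.** *Step 1: adding nearby apices.* Enlarge $\bar Z$ to a set $\bar A$ by adding every segment that joins a point of $\bar Z$ to an apex of $\bar X$ at distance at most $\rho/2$ from that point.

The set $\bar A$ is $\bar J$-invariant and lies in $\bar Z^{+\rho}$. By slimness of quadrilaterals it is $4\delta$-quasiconvex. Since the apices of $\bar X$ are $2\rho$-separated,
$$\text{every apex at distance less than }\rho/2\text{ from }\bar A\text{ belongs to }\bar A.\tag{2}$$
Let $A\subset\dot X$ be the preimage of $\bar A$. Note that $\dot d(z,A)=\bar d(\bar z,\bar A)$ for all $z\in\dot X$.

*Step 2: if $x,y\in A$ and $\dot d(x,y)\le100\delta$, then every segment $[x,y]$ lies in $A^{+5\delta}$.*

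If $\bar d(\bar x,\bar y)=\dot d(x,y)$, then $[x,y]$ projects to a segment of $\bar X$, and so lies in $A^{+4\delta}$.

Otherwise, some non-trivial element of $\mathcal N$ moves $y$ by at most $200\delta$. By (S), $y$ is within $200\delta$ of an apex $v$, and $v\in A$ by (2). The distances from $x$ and $y$ to $v$ are less than $\rho$, so they are preserved in $\bar X$. Hence $[x,v]$ and $[v,y]$ project to segments and lie in $A^{+4\delta}$. Slimness of triangles finishes this step.

*Step 3: a quasiconvex component.* Call two points of $A$ equivalent if they are joined by a chain in $A$ with steps at most $100\delta$. The connected set $\Omega$ lies in a single class, which we call $W$. We show that $W$ is $7\delta$-quasiconvex in $\dot X$.

If $x,y\in W$ and $\dot d(x,y)\le100\delta$, then every point of $A$ within $6\delta$ of $[x,y]$ is within $100\delta$ of $x$ or $y$. So Step 2 gives
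$$[x,y]\subset W^{+5\delta}.\tag{3}$$

For general $x,y\in W$ we use induction on the number of steps in a chain from $x$ to $y$. Let $y'$ be the point of the chain before $y$. The induction hypothesis for $[x,y']$, together with (3) for $[y',y]$, gives $[x,y]\subset W^{+8\delta}$.

Let $u\in[x,y]$. Take points $u_-,u_+$ on either side of $u$ at arc length $12\delta$ from it, stopping at an end of $[x,y]$ if one is reached first. Join $u_\pm$ to points $w_\pm\in W$ by segments of length at most $9\delta$. Use the constant segment when $u_\pm$ is an end of $[x,y]$.

Each of these two segments either is the single point $w_\pm$ or stays more than $2\delta$ away from $u$. By slimness of quadrilaterals, $u$ is within $2\delta$ of $[w_-,w_+]$. Since $\dot d(w_-,w_+)\le42\delta$, (3) gives $u\in W^{+7\delta}$. This completes the induction.

*Step 4: the subgroup.* The preimage of $\bar J$ in $G$ preserves $A$ and permutes its classes. Let $J$ be the stabilizer of $W$ in this preimage.

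Fix $o\in\Omega$ and let $\bar g\in\bar J$. Join $\bar o$ to $\bar g\bar o$ by a chain in $\bar Z$ with steps at most $\delta$. Lift it to a chain in $A$ starting at $o$, with steps at most $2\delta$. The lifted chain ends at $go$ for some lift $g$ of $\bar g$. Then $gW=W$. Thus $J$ maps onto $\bar J$.

*Step 5: the set.* Let $Z$ be the hull of $W\cap X$, taken in $X$. It is $J$-invariant, path-connected and $2\delta$-quasiconvex, and it contains $\Omega$. By Lemma 4.1 and Step 3, it lies within $\dot d$-distance $O(1)$ of $W$. This proves (a).

If $v\in W$, then $H_v$ preserves $W$, because it lies in $\mathcal N$ and fixes $v$. So $H_v\le J$.

If $v\notin W$, then $\dot d(v,W)>10\delta$, by (2) and the definition of $W$. By Step 3 and Lemma 4.2, $\operatorname{diam}\pi_v(W\cap X)=O(1)$. Then (P3) gives $\operatorname{diam}\pi_v(Z)=O(1)$. This proves (b). ∎

## 5. Square-free graphs on every floor

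**Proposition 5.1.** *There is $n_0$ such that the following holds for every admissible $n\ge n_0$ and all $i,\ell\geq1$. There is a locally finite, left-invariant, square-free graph with vertex set $G_i$ in which the word-metric ball of radius $\ell$ about $1$ is a clique.*

**Proof.** *Step 1: going down the tower.* Let $o_0\in X_0$ be the identity vertex. Let $\Omega_0$ be the finite subtree spanned by the words of length at most $2\ell$. Write $o_k$ and $\Omega_k$ for their images in $X_k$.

Put $Z_i=\operatorname{hull}(\Omega_i)$, which is bounded, and $J_i=\{1\}$. Apply Lemma 4.4 for $k=i-1,\dots,0$. We obtain sets $Z_k\supset\Omega_k$ and subgroups $J_k\le G_k$ preserving them, with $J_k$ mapping onto $J_{k+1}$.

Define
$$K_0=\{g\in F: go_0\in Z_0\},$$
and let $K_k$ be the image of $K_0$ in $G_k$. Since $Z_0$ is connected, $K_0$ is the vertex set of a subtree of the Cayley tree. It contains all words of length at most $2\ell$. Since $J_0$ maps onto $J_k$, we have $J_kK_k=K_k$.

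Put $\beta'=\beta/(1-\lambda)=O(1)$. Then
$$K_ko_k\subset Z_k^{+\beta'}\qquad(0\le k\le i).\tag{4}$$
This is clear for $k=0$. It passes from $k$ to $k+1$ by Lemma 4.4(a), because $\varphi_k$ is $\lambda$-Lipschitz and $\lambda\beta'+\beta=\beta'$. Taking $k=i$ and using properness, we see that **$K_i$ is finite**.

There is also a constant $\tau'=O(1)$ such that, for all $k<i$, $g\in G_k$ and $v\in\mathcal V_k$,
$$a,b\in gK_k,\quad d_v(ao_k,bo_k)>\tau'\quad\Longrightarrow\quad H_v\,gK_k=gK_k.\tag{5}$$
Indeed, by (4) and (P1), a suitable $\tau'=\tau+2\beta'+O(1)$ forces $\operatorname{diam}\pi_{g^{-1}v}(Z_k)>\tau$. Lemma 4.4(b) then gives $g^{-1}H_vg\le J_k$.

Choose $n_0\ge n_1$ so that, for $n\ge n_0$, the lower bound $cn-O(1)$ of Lemma 4.3 exceeds $4\tau'$. This choice is independent of $i$ and $\ell$.

*Step 2: lifting cycles.* Call $(g_1,g_2,g_3,g_4)\in G_k^4$ a *cycle* if $g_jK_k\cap g_{j+1}K_k\ne\emptyset$ for all $j$ modulo $4$. We claim that for $k<i$, every cycle $(\bar g_j)$ in $G_{k+1}$ lifts to a cycle in $G_k$. The argument is modelled on the lifting of polygons in [DHS].

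Choose $\bar a_0,\dots,\bar a_4$ with $\bar a_4=\bar a_0$ and $\bar a_{j-1},\bar a_j\in\bar g_jK_{k+1}$. Since $K_k$ maps onto $K_{k+1}$, we can successively choose lifts $a_0,g_1,a_1,\dots,g_4,a_4$ such that
$$a_{j-1},\,a_j\in g_jK_k\qquad(1\le j\le4).\tag{6}$$
Then $a_4=\nu a_0$ for some $\nu\in\mathcal N_k$. If $\nu=1$, we are done.

Otherwise, apply Lemma 4.3 to $x=a_0o_k$ and $\nu$, obtaining $v$ and $h\in H_v$. Since $d_v(a_0o_k,a_4o_k)>4\tau'$, there is $j$ with $d_v(a_{j-1}o_k,a_jo_k)>\tau'$. By (5), $h$ preserves $g_jK_k$.

Replace $a_l$ by $ha_l$ for $l\ge j$, and replace $g_l$ by $hg_l$ for $l>j$. The new elements are lifts of the same elements of $G_{k+1}$, and (6) still holds. The distance $\dot d(a_0o_k,a_4o_k)$ has dropped by at least $5\delta$. So after finitely many such replacements we reach $\nu=1$. This proves the claim.

*Step 3: the graph.* Join distinct $g,g'\in G_i$ when $gK_i\cap g'K_i\ne\emptyset$. This graph is left-invariant, and it is locally finite because $K_i$ is finite. If $g$ and $g'$ have length at most $\ell$, then $g'\in gK_i\cap g'K_i$. So the ball of radius $\ell$ is a clique.

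By Step 2, any 4-cycle of the graph lifts to a cycle $(g_j)$ in $F$. The sets $T_j=g_jK_0$ are vertex sets of subtrees, and consecutive ones intersect. If $T_1\cap T_3=\emptyset$, then the shortest path from $T_1$ to $T_3$ lies in both $T_2$ and $T_4$. So in every case two opposite sets intersect. Their images in $G_i$ intersect too, and the 4-cycle has a chord. ∎

## 6. Proofs of the theorems

**Proof of Theorem A.** Take $n_0$ from Proposition 5.1. Put $R_i=\ker(F\to G_i)$ and $M_i=[R_i,R_i]R_i^q$. The group $R$ is the increasing union of the $R_i$, so $M$ is the increasing union of the $M_i$.

Choose $i\geq1$ with $U\subset M_i$, and choose $\ell\geq1$ bounding the lengths of the elements of $U$. Propositions 5.1 and 2.1, with $Q=G_i$, give $\theta\colon F\to P$ such that
$$U\subset\ker\theta\subset M_i\subset M.$$

Now let $U$ consist of all elements of $M$ of length at most $L$. Then $\theta(F)$ and $F/M$ satisfy the same relations of length at most $L$. Since $\theta(F)$ is residually finite, the same is true of some finite quotient of $\theta(F)$. So $F/M$ is LEF.

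The group $F/M$ is infinite because it maps onto $B(m,n)$. It satisfies $x^{qn}=1$ and maps onto $(\mathbb Z/qn)^m$, so its exponent is exactly $qn$. ∎

**Proof of Theorem B.** We first write $N=qn$ with $q\ge2$ and $n\ge n_0$ admissible. This is possible for all large composite $N$:

* If $N$ is odd, take its largest proper divisor, which is at least $\sqrt N$.
* If $N$ is even and its odd part is at least $n_0$, take that odd part.
* Otherwise $N$ is divisible by $256$, because $N$ is large. Take $n=N/2$.

Only the last case uses the even-exponent tower of [C2]. Let $M$ be as in Theorem A.

(1) This is Theorem A.

(2) Apply Theorem A to $U=\{w_1^N,\dots,w_t^N\}$. The given group maps onto $\Lambda=\theta(F)$, and $\Lambda$ maps onto the infinite finitely generated torsion group $B(m,n)$. So $\Lambda$ is not virtually abelian. It therefore has a non-abelian subgroup of finite index that embeds in a right-angled Artin group. By [AM], $\Lambda$ is large, and hence so is the given group.

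(3) Put $\Gamma_L=F/\langle\!\langle w^N:|w|\le L\rangle\!\rangle$. This group is large by (2), so it has arbitrarily large finite quotients.

(4) By the restricted Burnside theorem, there is a smallest subgroup $F_0$ of finite index in $F$ containing $F^N$. Let $d$ be its rank, and fix a basis of $F_0$. The image of $F_0$ in $\Gamma_j$ is large, so it has a finite simple quotient $\Sigma_j$.

We claim that $|\Sigma_j|\to\infty$. Otherwise, infinitely many of the maps $F_0\to\Sigma_j$ would have the same kernel. This kernel would contain $F^N$, since each element of $F^N$ is trivial in $\Gamma_j$ for all large $j$. That contradicts the minimality of $F_0$.

For fixed $L$ and all large $j$, every word of length at most $L$ in the basis of $F_0$ has order dividing $N$ in $\Sigma_j$. This proves (4). ∎
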